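# Sharp fluctuations of the Coulomb gas in three and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on the one-component plasma. For the periodic three-dimensional gas at almost every temperature, smooth linear statistics have standard deviation of order exactly $N^{1/6}$, and the corresponding sharp bound holds at every smaller scale. The previous bound was $N^{1/3}$. For the same gas at every temperature, the variance of the number of particles in a ball is comparable to its surface area. In every dimension $d\ge3$ and at every temperature, the fluctuations of the confined gas converge to the Gaussian free field for typical confining potentials, up to and including the edge of the droplet.

## 1. Introduction

### 1.1. Previous results

There are three basic predictions for the Coulomb gas of unit density in dimension $d$.

1. A smooth linear statistic at scale $R$ has variance of order $R^{d-2}$.
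2. The number of particles in a ball of radius $R$ has variance of order $R^{d-1}$ [MY, JLM].
3. The fluctuations of the electric potential converge to a Gaussian free field.

In dimension two, the central limit theorem was proved in [RV, AHM] at the determinantal temperature and in [LS, BBNY] at all temperatures. In dimension $d\ge3$, apart from weak-coupling expansions for a variant of the model [I], the best results known to us are the following.

* Serfaty [S1] bounded smooth linear statistics by $R^{d-2}$. In dimension three this gives variance $O(R^2)$, or fluctuations $O(N^{1/3})$ at the macroscopic scale. Cohen and Hernández [CH] gave a short proof of the macroscopic bound, also on the torus. Whether the truth is $N^{1/3}$ or $N^{1/6}$ was discussed by Chatterjee [Ch], who treated a hierarchical model.
* Lachièze-Rey [L] deduced from [S1] the number variance bound $O(R^2\log R)$ in dimension three. It holds for stationary infinite-volume limits, and in finite volume on a restricted range of scales after averaging over the centre.
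* The central limit theorem of [S1] for $d\geq3$ is conditional. It assumes the absence of phase transitions, and also an error rate in the free energy expansion that has not been proved.

### 1.2. The periodic gas in dimension three

Let $L=N^{1/3}$ and $\Lambda=\mathbb R^3/L\mathbb Z^3$. Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1/N$ on $\Lambda$. Put
$$H=\sum_{i<j}G(x_i-x_j),\qquad Z_N=N^{-N}\int_{\Lambda^N}e^{-\beta H},$$
and let $\mathbb P$ be the probability measure on $\Lambda^N$ proportional to $e^{-\beta H}$. This is the model of [CH], whose inverse temperature is our $\beta N^{-1/3}$.

The free energy $f(\beta)=-\lim N^{-1}\log Z_N$ exists (Proposition 9) and is concave. Call $\beta$ **regular** if $f'(\beta)$ exists and, for some $C$,
$$f(\beta+s)\ge f(\beta)+sf'(\beta)-Cs^2\qquad(|s|\le\beta/2).\tag{1.1}$$
Physically, there is no latent heat and the specific heat is finite. A concave function is twice differentiable almost everywhere, so almost every $\beta>0$ is regular.

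**Theorem 1 (optimal order).** *Let $\beta$ be regular, as is the case for almost every $\beta>0$. There is $C_\beta$ such that for all $N$, all $1\le R\le L/4$ and all $\varphi\in C^3_c(B_1)$,*
$$\frac R\beta\|\nabla\varphi\|_2^2-\frac{\|\Delta\varphi\|_2^2}{\beta^2R}\ \le\ \operatorname{Var}\sum_i\varphi(x_i/R)\ \le\ C_\beta\|\varphi\|_{C^3}^2\,R .$$
*The same holds with $R=L$ for $\varphi\in C^3(\mathbb R^3/\mathbb Z^3)$. In particular, nonconstant macroscopic statistics have standard deviation of order exactly $N^{1/6}$.*

**Theorem 2 (surface law).** *Let $\beta>0$ be arbitrary. Let $\Omega\subset B_1$ be a ball, or any smooth convex body with positive Gaussian curvature. There are $c,C>0$ such that for all $N$ and $1\le R\le L/4$,*
$$cR^2\le\operatorname{Var}\#\{i:x_i\in R\Omega\}\le CR^2 .$$
*For an arbitrary convex body, the same holds after averaging the variance over rotations of $\Omega$.*

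Local particle numbers have bounded moments of all orders (Proposition 4), so both theorems pass to every infinite-volume limit of the periodic gas. These limits are therefore class I hyperuniform at every temperature, and have hyperuniformity exponent exactly $2$ at almost every temperature. The new statements are the upper bounds. The lower bounds follow from an inequality of Mermin [M].

### 1.3. The confined gas in dimension $d\geq 3$

Let $g=c_d|x|^{2-d}$ solve $-\Delta g=\delta_0$ in $\mathbb R^d$. Let $\mathbb P_N^U$ be the probability measure proportional to
$$\exp\Big(-b_N\Big[\sum_{i<j}g(x_i-x_j)+N\sum_iU(x_i)\Big]\Big).$$
We assume only that $Nb_N\to\infty$. A fixed microscopic temperature corresponds to $b_N=\beta N^{2/d-1}$.

Suppose $U\in C^2$ and $U(x)/\log|x|\to\infty$. We use the following standard facts [S2, Chapters 2–3].

* The functional $\frac12\iint g\,d\mu\, d\mu+\int U d\mu$ has a unique minimizer $\mu_U$ among probability measures.
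* There is a constant $c_U$ such that $\zeta_U=g*\mu_U+U-c_U\ge0$. The *droplet* $\Sigma_U=\{\zeta_U=0\}$ is compact, and $\mu_U=\Delta U\,1_{\Sigma_U}dx$.
* Under $\mathbb P_N^U$, the empirical measure converges weakly to $\mu_U$ in probability.

For a Schwartz function $\varphi\in\mathcal S$, define
$$X_N(\varphi)=\sqrt{b_N}\Big(\sum_i\varphi(x_i)-\mathbb E_N^U\sum_i\varphi(x_i)\Big),$$
$$Q_U(\varphi)=\min\big\{\|\nabla\psi\|_2^2:\ \psi\in\dot H^1(\mathbb R^d),\ \nabla\psi=\nabla\varphi\text{ a.e. on }\Sigma_U\big\}.$$
Call $(U,\varphi)$ **good** if $\Delta U>0$ a.e. on $\Sigma_U$ and either

* (a) $\operatorname{supp}\varphi\subset\Sigma_U$, or
* (b) $\Sigma_U$ is the closure of a connected Lipschitz domain.

In case (a), $Q_U(\varphi)=\int|\nabla\varphi|^2$. In case (b), it is the Dirichlet energy of the harmonic extension of $\varphi+c$ from $\Sigma_U$, minimized over constants $c$.

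Fix $V\in C^2$ with $V/\log|x|\to\infty$. Let $(\chi_j)_{j\ge1}$ be the Hermite functions on $\mathbb R^d$, ordered by degree. Put $a_j=\varepsilon j^{-m}$, where $\varepsilon>0$ is arbitrary and $m$ is any number with $\sum a_j\|\chi_j\|_{C^2}<\infty$. Let the $\xi_j$ be independent and uniform on $[-1,1]$, and set
$$U_\xi=V+\sum_ja_j\xi_j\chi_j .$$
The perturbation does not depend on $N$, and can be made arbitrarily small in any $C^k$ norm.

**Theorem 3 (Gaussian free field).** *Let $d\ge3$, $Nb_N\to\infty$ and $\varphi\in\mathcal S$. On any event on which $(U_\xi,\varphi)$ is good,*
$$\mathbb E_N^{U_\xi}X_N(\varphi)^2\to Q_{U_\xi}(\varphi),\qquad \mathbb E_N^{U_\xi}e^{isX_N(\varphi)}\to e^{-s^2Q_{U_\xi}(\varphi)/2}\quad(s\in\mathbb R),$$
*in probability with respect to $\xi$.*

The statement is quenched: $\xi$ is frozen, and the Gaussian fluctuations are thermal. For example, take $V=|x|^2$, $m$ large and $\varepsilon$ small. Then (b) holds for every $\xi$ by stability of regular free boundaries [SS], so all test functions are allowed.

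We do not prove Theorem 1 at the exceptional temperatures, nor a central limit theorem for each individual potential. In the temperature range of Theorem 3, the variance convergence does fail for some potentials (Remark 15).

### 1.4. Method

Theorem 2 follows from a uniform second moment bound for the potential at a point. The lower tail comes from the resampling idea of [CH]. The upper tail comes from a maximum principle, a tool used for the Coulomb gas in a different way by Thoma [T].

For Theorem 1, we compute the free energy of an ellipsoid up to an error of surface order. Deforming a ball then shows that its stress tensor concentrates, and a Ward identity converts this into the variance bound. Sliding localization is in the spirit of [GS], and the decoupling of states of constant density comes from [LLS]. Ward identities and transport are used for fluctuations in [AHM, BBNY, LS, S1].

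Theorem 3 needs no free energy expansion. A sum rule in the spirit of [M] shows that a Cramér–Rao inequality is asymptotically an equality on average over $\xi$. This forces Gaussianity by Stein's argument (compare [LLW]). Averaging over a small perturbation is borrowed from spin glass theory [GG].

## 2. The potential and the surface law

In Sections 2–5, $d=3$. Constants do not depend on $N$, on positions, or on the scale $\ell$ introduced below. In Sections 2–4 they are locally uniform in $\beta$. We may take $L$ large. By scaling,
$$|\nabla^jG(r)|\le C_j|r|^{-1-j},\qquad |\nabla^j(G-g)(r)|\le C_jL^{-1-j}\quad(|r|\le L/4\text{ in the second bound}).$$

We also consider $n$ particles in the same torus, with Gibbs measure $\mathbb P_n$ and $Z_n=N^{-n}\int_{\Lambda^n} e^{-\beta H}$. Write
$$\mu=\sum_i\delta_{x_i},\quad \nu=\mu-dx,\quad h=G*\mu,\quad h_i=h-G(\cdot-x_i),\quad e_i=h_i(x_i).$$
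Thus $\sum_ie_i=2H$. We write $h_\pm\geq0$ for the positive and negative parts of $h$.

Fix a smooth radial probability density $\eta$ supported in $B_1$ with $\hat\eta\ge0$. By Newton's theorem, $Y=g-g*\eta$ is nonnegative and supported in $B_1$, and
$$G=G*\eta+Y-N^{-1}\textstyle\int Y.$$
The kernel $G*\eta$ is bounded and positive definite, so $H\ge-Cn(1+n/N)$. Jensen's inequality gives, for every configuration,
$$\frac1n\sum_ie^{\beta e_i}\ge e^{-C(1+n/N)}.\tag{2.1}$$
Now $\mathbb E_ne^{\beta e_i}=Z_{n-1}/Z_n$. Using translation invariance and $\int h=0$, we get
$$1\le \mathbb E_ne^{-\beta h(x)}=\frac{Z_{n+1}}{Z_n}\le e^{C(1+n/N)},\tag{2.2}$$
$$\mathbb E_n\sum_{x_i\in A}e^{\beta e_i}=\frac nN\frac{Z_{n-1}}{Z_n}|A|\le\frac nN|A|.\tag{2.3}$$

**Proposition 4.** *Let $\Xi(x)=1+\mu(B(x,1))+\int_{B(x,1)}|h|$. For $n\in\{N,N+1\}$ and $p<\infty$, we have $\mathbb E_n\Xi(x)^p\le C_p$ and $\mathbb E_nh(x)^2\le C$.*

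*Proof.* Lift everything periodically to $\mathbb R^3$. By (2.2) and (2.3), all moments of
$$T(a)=1+\max_{x_i\in B(a,4)}(e_i)_++\int_{B(a,4)}h_-$$
are bounded. Let $u=h*\eta$. Clearly $u(x)\ge-CT(x)$.

For the upper bound, let $y$ maximize $u(y)-|y-x|^2/12$. Then
$$n/N-\mu*\eta(y)=\Delta u(y)\le\tfrac12,$$
so some particle $x_i$ lies within distance $1$ of $y$. Since $\Delta h_i\le1$, the mean value inequality bounds the average of $h_i$ over $B(x_i,2)$ by $e_i+C$. The same bound then holds for $h$. If $a\in x+\mathbb Z^3$ is nearest to $y$, it follows that
$$u(y)\le C\int_{B(x_i,2)}h_+=C\int_{B(x_i,2)}(h+h_-)\le CT(a).$$
Hence $u(x)\le CT(a)-|a-x|^2/24$. If $u(x)>0$, this forces $|a-x|^2\le CT(a)$. Therefore
$$u_+(x)^p\le C_p\sum_{a\in x+\mathbb Z^3}\frac{T(a)^{p+2}}{(1+|a-x|)^4},$$
and all moments of $u(x)$ are bounded.

Let $\theta\ge0$ be a smooth cutoff equal to $1$ on $B(x,2)$. Then
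$$\mu(B(x,1))\le\int\theta\,(\mu*\eta)=\frac nN\int\theta-\int u\,\Delta\theta,$$
which has bounded moments. Finally $h=u+Y*\mu+O(1)$ and $Y\in L^2(\mathbb R^3)$. So $\int_{B(x,1)}h^2$ has bounded moments, and translation invariance completes the proof. ∎

For $k\in(2\pi/L)\mathbb Z^3\setminus\{0\}$, let $\rho_k=\sum_je^{ik\cdot x_j}$ and $S(k)=N^{-1}\mathbb E|\rho_k|^2$. Translation invariance and Proposition 4 give
$$\operatorname{Var}\int\phi\,d\mu=\frac1N\sum_{k\neq0}|\hat\phi(k)|^2S(k),\qquad \frac1N\sum_{k\neq0}\frac{S(k)}{|k|^4}=\mathbb Eh(0)^2\le C.\tag{2.4}$$

The Gibbs density vanishes to infinite order at collisions. This justifies all integrations by parts in this paper.

**Lemma 5 (Mermin).** $S(k)\ge|k|^2/(|k|^2+\beta)$.

*Proof.* For $a=1,2,3$, let $D_a=\sum_je^{ik\cdot x_j}(\beta\partial_{j,a}H-ik_a)$. Integration by parts gives $\mathbb E\bar\rho_kD_a=-ik_aN$ and
$$\sum_a\mathbb E|D_a|^2=N|k|^2+\beta\,\mathbb E\sum_{j\ne l}\big(1-e^{ik\cdot(x_j-x_l)}\big)\Delta G(x_j-x_l)\le N(|k|^2+\beta),$$
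because $\Delta G=1/N$ away from the origin. Apply Cauchy–Schwarz. ∎

The lower bound in Theorem 1 follows, since $S(k)\ge|k|^2/\beta-|k|^4/\beta^2$.

**Proof of Theorem 2.** For a smooth convex body with positive curvature, $|\hat1_\Omega(k)|^2\le C|k|^{-4}$ [H]. For any convex body, this holds on average over each sphere $|k|=\text{const}$ [BHI]. Thus $|\hat1_{R\Omega}(k)|^2\le CR^2|k|^{-4}$, pointwise or on average over rotations. The upper bounds follow from (2.4).

The function $\beta/(|k|^2+\beta)$ is the Fourier transform of the probability density $\beta e^{-\sqrt\beta|z|}/4\pi|z|$. Lemma 5 and Plancherel's identity therefore give
$$\operatorname{Var}\mu(R\Omega)\ge c\int_{1/2\le|z|\le1}|R\Omega\setminus(R\Omega+z)|\,dz.$$
At most $CR$ translations by $z$ move $R\Omega$ off itself. So the integrand is at least $|R\Omega|/(CR)\ge cR^2$. ∎

## 3. Quadratic statistics

From now on $\ell_0\le\ell\le L/100$, where $\ell_0$ is a large constant. An *admissible ellipsoid* is a set $D=AB_\ell$ with $\det A=1$ and $\|A\|,\|A^{-1}\|\le2$. As in Theorem 2,
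$$\mathbb E\,\nu(D)^2\le C\ell^2.\tag{3.1}$$
We write $r=x-y$, let $\|\cdot\|_p$ denote the norm of a random variable in $L^p(\mathbb P)$, and put
$$[K]=\frac12\iint_{x\ne y}K(x,y)\,d\nu(x)\,d\nu(y).$$
In particular $H=[G(r)]$, for any number of particles.

**Lemma 6.** *Let $K$ be $C^1$ off the diagonal. Suppose that off the diagonal and the hypersurface $\{r\in\partial(2D)\}$ it is smooth, with*
$$|\nabla^jK|\le s|r|^{-j}\qquad(0\le j\le4).$$
*Suppose $K(x,y)=0$ unless $x\in\mathcal U$, where $\mathcal U$ is $\Lambda$ or a ball of radius at least $1$. Then $\|[K]\|_p\le C_ps|\mathcal U|$.*

*Proof.* Put
$$\omega(x,y)=s\,1_{\{\operatorname{dist}(x,\mathcal U)\le10\}}\Big((1+|r|)^{-4}+\ell^{-2}1_{\{\operatorname{dist}(r,\partial(2D))\le10\}}\Big).$$
Then $\iint\omega\le Cs|\mathcal U|$. On $B(x,2)\times B(y,2)$, the kernel $K$ is within $C\omega(x,y)$ of a polynomial of degree at most $3$. Indeed, take zero near the diagonal, the first-order Taylor polynomial near the hypersurface, and the third-order Taylor polynomial elsewhere.

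Let $K_1=\kappa*K$, where $\kappa$ is smooth, is supported in the unit ball of $\mathbb R^6$, and reproduces polynomials of degree at most $3$. On $B(x,1)\times B(y,1)$, both $|K-K_1|$ and $|\Delta_x\Delta_yK_1|$ are at most $C\omega(x,y)$. Since $\nu=-\Delta h$,
$$2[K]=\iint(\Delta_x\Delta_yK_1)\,h(x)h(y)\,dx\,dy-\sum_iK_1(x_i,x_i)+2[K-K_1].$$
Each term is bounded by $C\iint\omega(x,y)\Xi(x)\Xi(y)\,dx\,dy$. Apply Proposition 4. ∎

For a kernel $\tilde g$ and a set $A$, write $H_A^{\tilde g}=[\tilde g(r)1_A(x)1_A(y)]$.

**Lemma 7.** *Let $\tilde g$ be $g$, or the periodic kernel of any cubic torus of side at least $100\ell$. For admissible $D$,*
$$\mathbb EH_D^{\tilde g}=\frac{|D|}N\mathbb EH+O(\ell^2),\qquad \mathbb EH^G_{\Lambda\setminus D}=\Big(1-\frac{|D|}N\Big)\mathbb EH+O(\ell^2).$$

*Proof.* Let $\gamma(r)=|D\cap(D+r)|$. With $\sigma=|A^{-1}r|/2\ell$, we have $\gamma=|D|(1-\frac32\sigma+\frac12\sigma^3)$ for $\sigma\le1$, and $\gamma=0$ otherwise. Note that $\gamma$ vanishes to second order at $\sigma=1$.

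Averaging over translations gives $N\,\mathbb EH_D^{\tilde g}=\mathbb E[\gamma\tilde g]$. The kernel $|D|G-\gamma\tilde g$ equals $|D|G$ outside $2D$, and inside $2D$ it equals
$$(|D|-\gamma)g+|D|(G-g)-\gamma(\tilde g-g).$$
So it satisfies Lemma 6 with $s=C\ell^2$ and $\mathcal U=\Lambda$. This proves the first formula. For the second, expand $(1-1_D(x))(1-1_D(y))$ and use $\mathbb E[G(r)1_D(x)]=|D|\,\mathbb EH/N$. ∎

For the ball $B=B(z,\ell)$ and a symmetric matrix $M$, define the energy and the stress
$$H_z=H^g_B,\qquad W_z(M)=[Mr\cdot\nabla g(r)\,1_B(x)1_B(y)].$$

**Lemma 8.** *Fix $\psi_0\in C_c^\infty(B_2)$. Let $\psi=\psi_0(\cdot/\ell)$ and $\phi=\psi*1_{B_\ell}/|B_\ell|$. Put $\mathcal A=[(\nabla\phi(x)-\nabla\phi(y))\cdot\nabla G(r)]$. Then*
$$\Big\|\frac1{|B_\ell|}\int\psi(z)H_z\,dz-\frac12\Big(\sum_i\phi(x_i)e_i-\int\phi h\Big)\Big\|_p\le C_p\ell^2,\tag{3.2}$$
$$\Big\|\frac1{|B_\ell|}\int W_z(\nabla^2\psi(z))\,dz-\mathcal A\Big\|_p\le C_p.\tag{3.3}$$

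*Proof.* For a smooth function $a$, set $\bar a(x,y)=|B_\ell|^{-1}\int_{B(x,\ell)\cap B(y,\ell)}a$. We must bound $[K]$ for the two kernels
$$K^{(1)}=\bar\psi\,g(r)-\phi(x)G(r),\qquad K^{(2)}=\overline{\nabla^2\psi}\,r\cdot\nabla g(r)-(\nabla\phi(x)-\nabla\phi(y))\cdot\nabla G(r).$$
Let $\theta(r)$ be a cutoff at scale $\ell$, equal to $1$ on $B_{3\ell}$ and supported in $B_{4\ell}$.

*Far parts.* The kernel $(1-\theta)K^{(1)}=-(1-\theta)\phi(x)G$ is smooth and vanishes near the diagonal. Since $\Delta G=1/N$ away from $0$,
$$|\Delta_x\Delta_y((1-\theta)K^{(1)})|\le C\ell^{-2}1_{\{|x|\le3\ell\}}\big(\ell^{-3}1_{\{|y|\le7\ell\}}+N^{-1}\big).$$
Integrating against $h(x)h(y)$ gives a contribution $O(\ell)$ in $L^p$. The two terms of $(1-\theta)K^{(2)}$ obey the same bound, up to exchanging $x$ and $y$, with an extra factor $\ell^{-2}$.

*Near parts.* We claim that $\theta K^{(1)}$ and $\theta K^{(2)}$ satisfy Lemma 6 with $D=B_\ell$, $\mathcal U=B_{7\ell}$, and $s=C\ell^{-1}$ and $s=C\ell^{-3}$ respectively. This gives the lemma.

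The terms involving $G-g$ satisfy these bounds directly. So replace $G$ by $g$ and scale to $\ell=1$. Use the coordinates $c=(x+y)/2$, $|r|$ and $\hat r=r/|r|$. For $|r|\le2$,
$$|B_1|\,\bar a=\sum_\pm\int_{|r|/2}^1\ \int_{w\perp\hat r,\ |w|^2\le1-t^2}a\big(c\pm(t-|r|/2)\hat r+w\big)\,dw\,dt.$$
The integral of a smooth function over a centred disc is a smooth function of the squared radius, and vanishes at radius zero. Hence $\bar a$ is smooth in $(c,|r|,\hat r)$ for $0\le|r|\le2$, and vanishes to second order at $|r|=2$.

At $|r|=0$ we have $\bar\psi=\phi$ and $\overline{\nabla^2\psi}=\nabla^2\phi$. Also $\nabla\phi(x)-\nabla\phi(y)=\int_0^1\nabla^2\phi(y+tr)\,r\,dt$. So the $1/|r|$ singularities cancel in both kernels. The kernels are thus smooth functions of $(c,|r|,\hat r)$ on each of the ranges $0\le|r|\le2$ and $2\le|r|\le4$, and are $C^1$ across $|r|=2$. Their $j$th Cartesian derivatives are $O(|r|^{-j})$. Scaling back proves the claim. ∎

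## 4. The free energy up to surface order

Let $\Pi_A$ be the unit-intensity Poisson process on $A$. For a law $\mathsf Q$ on configurations in $A$, let $\operatorname{Ent}(\mathsf Q)$ be its relative entropy with respect to $\Pi_A$. We use the variational principle
$$\mathbb E_{\mathsf Q}F\le\operatorname{Ent}(\mathsf Q)+\log\int e^Fd\Pi_A,\tag{4.1}$$
in which equality holds when $\mathsf Q\propto e^F\Pi_A$. Put $f_N=-N^{-1}\log Z_N$.

**Proposition 9.** *The limit $f=\lim f_N$ exists, and $|f_N-f|\le C/L$. Moreover, there is $C_0$ such that for every admissible ellipsoid,*
$$\int\exp\big(-\beta H_D^g-C_0\ell^{-2}\nu(D)^2\big)\,d\Pi_D\le\exp\big(-|D|f(\beta)+C\ell^2\big).\tag{4.2}$$

*Proof.* **Step 1: restrictions of the Gibbs measure.** Let $\mathbb P_A$ be the law of the configuration in an open set $A\subset\Lambda$. We have
$$\operatorname{Ent}(\mathbb P_A)\le\frac{|A|}N\operatorname{Ent}(\mathbb P).$$
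To see this, recall Shearer's inequality for entropy relative to a product measure [MT]: if each coordinate lies in at most $k$ sets of a family, the entropies of the corresponding marginals sum to at most $k$ times the total entropy. When $A$ is a union of dyadic cubes, apply this to all grid translates of $A$ and use translation invariance. A general open set follows by exhaustion.

Also $\beta\mathbb EH+\operatorname{Ent}(\mathbb P)=Nf_N-\log\Pi_\Lambda(n=N)\le Nf_N+C\log N$. With Lemma 7, this gives
$$\beta\,\mathbb EH_D^{\tilde g}+\operatorname{Ent}(\mathbb P_D)\le|D|f_N+C\ell^2,\tag{4.3}$$
$$\beta\,\mathbb EH^G_{\Lambda\setminus D}+\operatorname{Ent}(\mathbb P_{\Lambda\setminus D})\le(N-|D|)f_N+C(\ell^2+\log N).\tag{4.4}$$

**Step 2: refilling the hole.** Let $\mathsf Q$ be any law on configurations in $D$ with finite entropy, finite energy and $\mathbb E_{\mathsf Q}\nu(D)^2<\infty$. Let $\mathsf R=\mathbb P_{\Lambda\setminus D}\otimes\mathsf Q$, and let $n$ be its random number of particles. Since $\int Z_n^{-1}e^{-\beta H}d\Pi_\Lambda=1$, (4.1) gives
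$$\beta\,\mathbb E_{\mathsf R}H+\operatorname{Ent}(\mathsf R)\ge-\mathbb E_{\mathsf R}\log Z_n .$$
By (2.2),
$$-\log Z_n\ge Nf_N-C(n-N)_+(1+n/N)\ge Nf_N-C\ell^2-C\ell^{-2}(n-N)^2 .$$
By (3.1), $\mathbb E_{\mathsf R}(n-N)^2\le C\ell^2+2\mathbb E_{\mathsf Q}\nu(D)^2$.

The outside configuration has intensity exactly $1$ and is independent of the inside. So the interaction between inside and outside has mean zero, *whatever $\mathsf Q$ is*. Subtracting (4.4), we obtain
$$\beta\,\mathbb E_{\mathsf Q}H_D^G+\operatorname{Ent}(\mathsf Q)+C\ell^{-2}\mathbb E_{\mathsf Q}\nu(D)^2\ge|D|f_N-C(\ell^2+\log N).\tag{4.5}$$

**Step 3: the rate.** Take a second torus of volume $N'\in[N/8,8N]$ and side $L'$, and let $\ell=\min(L,L')/100$. In (4.5), let $\mathsf Q$ be the restriction to $B_\ell$ of the gas on the second torus. Bound the left side by (3.1) and (4.3) for that torus, with $\tilde g=G$. This gives $f_N\le f_{N'}+C/L$. By symmetry $|f_N-f_{N'}|\le C/L$. Summing over dyadic scales proves the first assertion.

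**Step 4: the ellipsoid.** Apply (4.5) on a torus of side $\lceil\ell\rceil^4$. There $|f_N-f|\le C\ell^{-4}$, $\log N\le C\ell^2$, and
$$|H_D^G-H_D^g|\le C\ell^{-4}(\mu(D)+|D|)^2\le C\ell^2+C\ell^{-4}\nu(D)^2 .$$
Hence $\mathbb E_{\mathsf Q}(\beta H_D^g+C_0\ell^{-2}\nu(D)^2)+\operatorname{Ent}(\mathsf Q)\ge|D|f-C\ell^2$. Choosing the optimal $\mathsf Q$ in (4.1) gives (4.2). ∎

## 5. Proof of Theorem 1

**Lemma 10.** *There is $C_1$ such that, for $B=B(z,\ell)$ and every configuration,*
$$\mathcal E_z:=H_z+C_1\mu(B)+|B|\ \ge\ \mu(B)+|B|.$$
*If $K(r)$ is even, homogeneous of degree $-1$ and smooth away from $0$, then $|H_B^K|\le C_K\mathcal E_z$. The constant depends only on finitely many derivatives of $K$ on the unit sphere.*

*Proof.* Write $g=g_1+g_2$, with $g_2=e^{-|r|}/4\pi|r|$ and $\hat g_1=|k|^{-2}(1+|k|^2)^{-1}$. Let $\theta$ be a radial cutoff at unit scale, equal to $1$ near $0$. For large $C$, we have $|K\theta|\le Cg_2$, and the Fourier transform of $K(1-\theta)$ is bounded in absolute value by $C\hat g_1$.

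So $Cg\pm K=K_a+K_b$, where $K_a$ is bounded, continuous and positive definite, and $K_b\ge0$ is integrable. Then $H_B^{K_a}\ge-\frac12K_a(0)\mu(B)$ and $H_B^{K_b}\ge-\|K_b\|_{L^1}\mu(B)$. Thus $|H_B^K|\le CH_z+C'\mu(B)$. The case $K=0$ gives the first assertion, and the second follows. ∎

From now on $\beta$ is regular. Define the centred stress
$$\Theta_z(M)=W_z(M)+\tfrac13f'(\beta)|B_\ell|\operatorname{tr}M .$$

**Lemma 11 (concentration of the stress).** $\ \mathbb E\big(\Theta_z(M)^2/\mathcal E_z\big)\le C\ell^2\|M\|^2$.

*Proof.* Take $z=0$, $B=B_\ell$ and $\|M\|\le1$, and write $\Theta=\Theta_0(M)$, $\mathcal E=\mathcal E_0$. For $|t|\le\frac1{10}$, put $\beta_t=\beta e^{-t\operatorname{tr}M/3}$ and
$$\Phi(t)=\beta\,[g(e^{tM}r)1_B(x)1_B(y)]-|B|f(\beta_t).$$
Let $M_0$ be the traceless part of $M$. Then $\beta g(e^{tM}r)=\beta_tg(e^{tM_0}r)$. The map $e^{tM_0}$ preserves volume and sends $B$ to an admissible ellipsoid. So (4.2) at inverse temperature $\beta_t$ gives
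$$\int\exp\big(-\Phi(t)-C_0\ell^{-2}\nu(B)^2\big)d\Pi_B\le e^{C\ell^2}.$$
Let $\mathcal T$ be a grid in $[-\frac1{10},\frac1{10}]$ with $O(\ell)$ points and mesh at most $1/\ell$. Summing over $\mathcal T$, the same bound holds with $\Phi(t)$ replaced by $\min_{\mathcal T}\Phi$. By (4.1) and (3.1),
$$-\mathbb E\min_{\mathcal T}\Phi\le\operatorname{Ent}(\mathbb P_B)+C\ell^2 .$$
On the other hand, (4.3) and $|f_N-f|\le C/L$ give $\mathbb E\Phi(0)+\operatorname{Ent}(\mathbb P_B)\le C\ell^2$. Therefore
$$\mathbb E\big(\Phi(0)-\min_{\mathcal T}\Phi\big)\le C\ell^2.\tag{5.1}$$

Apply Lemma 10 to the first two $t$-derivatives of $g(e^{tM}r)$, and use (1.1). For every configuration,
$$|\Theta|\le C\mathcal E,\qquad \Phi(t)\le\Phi(0)+t\beta\Theta+C_2t^2\mathcal E .$$
If $C_2$ is large enough, the minimizer $-\beta\Theta/(2C_2\mathcal E)$ of this quadratic lies in $[-\frac1{10},\frac1{10}]$. Taking the nearest grid point,
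$$\Phi(0)-\min_{\mathcal T}\Phi\ge\frac{\beta^2\Theta^2}{4C_2\mathcal E}-C_2\ell^{-2}\mathcal E.$$
Finally, $\beta\mathbb EH\le-\log Z_N\le0$, so $\mathbb E\mathcal E\le C\ell^3$ by Lemma 7. Now (5.1) gives the result. ∎

Fix a nonzero $\psi_0\ge0$ in $C_c^\infty(B_1)$, and let $\psi,\phi,\mathcal A$ be as in Lemma 8. Set
$$X=\int\phi\,d\nu,\qquad w=1+X^2 .$$
To use Lemma 11, we need to know that the local energy stays of volume order when the measure is weighted by $w$.

**Lemma 12.** $\ \int_{B_\ell}\mathbb E(w\,\mathcal E_z)\,dz\le C\ell^6\,\mathbb Ew$.

*Proof.* Apply Lemma 8 also to a function $\tilde\psi_0\ge1_{B_1}$, obtaining $\tilde\psi,\tilde\phi\geq0$. Under $\mathbb P_n$ with $n\in\{N,N+1\}$, we have $\int\phi\,d\nu=-\int h\Delta\phi+O(1)$. By Proposition 4, $X$ and $\int\tilde\phi\,d\nu$ are therefore $O(\ell)$ in every $L^p(\mathbb P_n)$. Since $\mathcal E_z\ge0$, (3.2) gives
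$$\frac1{|B_\ell|}\int_{B_\ell}\mathcal E_z\,dz\le\frac1{2\beta}\sum_i\tilde\phi(x_i)e^{\beta e_i}+\frac1{2\beta}\int\tilde\phi\,e^{-\beta h}+C\ell^3+\mathcal R,\qquad\|\mathcal R\|_4\le C\ell^2 .$$
We multiply by $w$ and bound each expectation by $C\ell^3\mathbb Ew$. The key point is that $|\phi|\le C$, so adding or removing one particle changes $w$ by a bounded factor.

*The remainder.* We have $\mathbb E(w|\mathcal R|)\le\|w^{1/2}\|_2\|w^{1/2}\|_4\|\mathcal R\|_4\le C\ell^3(\mathbb Ew)^{1/2}\le C\ell^3\mathbb Ew$.

*The sum.* Given the other particles, $x_i$ has density $e^{-\beta h_i}/\int e^{-\beta h_i}$. By Jensen's inequality this is at most $e^{-\beta h_i}/N$. So $\mathbb E(w\tilde\phi(x_i)e^{\beta e_i})\le CN^{-1}\ell^3\,\mathbb Ew$. Now sum over $i$.

*The integral.* Regard the integration variable as an extra particle. By (2.2),
$$\mathbb E_N\Big(w\int\tilde\phi e^{-\beta h}\Big)\le C\,\mathbb E_{N+1}\Big(w\int\tilde\phi\,d\mu\Big)\le C\ell^3\,\mathbb E_{N+1}w+C\ell^3 .$$
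The last step uses that $w=O(\ell^2)$ and $\int\tilde\phi\,d\nu=O(\ell)$ in $L^2(\mathbb P_{N+1})$. Finally,
$$\mathbb E_{N+1}(we^{\beta e_i})\le C\frac{Z_N}{Z_{N+1}}\mathbb E_Nw\le C\,\mathbb E_Nw.$$
Averaging over $i$ and using (2.1) gives $\mathbb E_{N+1}w\le C\mathbb E_Nw$. ∎

**Conclusion of the proof.** Write $\mu=\nu+dx$ and use $-G*\Delta\phi=\phi-N^{-1}\int\phi$. This gives
$$\sum_i\nabla\phi(x_i)\cdot\nabla_iH=X+\mathcal A.$$
Integration by parts against $X$ yields the Ward identity
$$\beta\,\mathbb EX^2+\beta\,\mathbb E(X\mathcal A)=\int|\nabla\phi|^2+\mathbb E\Big(X\sum_i\Delta\phi(x_i)\Big).$$
The last term equals $-N^{-1}\sum|k|^2|\hat\phi(k)|^2S(k)\le0$. Hence
$$\mathbb EX^2\le C\ell+|\mathbb E(X\mathcal A)|.$$

Since $\int\Delta\psi=0$, we may replace $W_z$ by $\Theta_z$ in (3.3). We have $\|\nabla^2\psi(z)\|\le C\ell^{-2}$, and $\psi$ is supported in $B_\ell$. Cauchy–Schwarz and Lemmas 11 and 12 give
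$$\begin{aligned}|\mathbb E(X\mathcal A)|&\le C\|X\|_2+\frac C{\ell^3}\Big(\int_{B_\ell}\mathbb E(w\mathcal E_z)\,dz\Big)^{1/2}\Big(\int_{B_\ell}\mathbb E\frac{\Theta_z(\nabla^2\psi(z))^2}{\mathcal E_z}\,dz\Big)^{1/2}\\&\le C\|X\|_2+C\ell^{-3}(\ell^6\,\mathbb Ew)^{1/2}(\ell^3\cdot\ell^2\cdot\ell^{-4})^{1/2}\\&\le C\ell^{1/2}(1+\mathbb EX^2)^{1/2}.\end{aligned}$$
It follows that $\mathbb EX^2\le C\ell$.

The function $\phi$ is nonnegative, is supported in $B_{2\ell}$, and has integral of order $\ell^3$. So $|\hat\phi(k)|\ge c\ell^3$ for $|k|\le1/(2\ell)$. By (2.4),
$$\frac1N\sum_{0<|k|\le\kappa}S(k)\le C\kappa^5\tag{5.2}$$
for $50/L\le\kappa\le1/(2\ell_0)$. For smaller $\kappa$, (5.2) follows by monotonicity, since the sum is empty when $\kappa<2\pi/L$. For larger $\kappa$, it follows from the second bound in (2.4).

The Fourier transform of $\varphi(\cdot/R)$ is at most $C\|\varphi\|_{C^3}R^3(1+R|k|)^{-3}$. Summing (5.2) over dyadic shells gives
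$$\operatorname{Var}\sum_i\varphi(x_i/R)\le C\|\varphi\|_{C^3}^2\sum_{j\ge0}R^62^{-6j}(2^j/R)^5\le C\|\varphi\|_{C^3}^2R.$$
This proves Theorem 1. ∎

## 6. Proof of Theorem 3

This section is independent of Sections 2–5. Write $b=b_N$, and let $H$ be the energy of the confined gas. A subscript $\xi$ refers to the potential $U_\xi$, and $\mathbb E=\mathbb E_N^{U_\xi}$. On the compact cube $[-1,1]^{\mathbb N}$, we write $d\xi$ and $|\cdot|$ for the law of $\xi$. Put
$$\sigma_N(\varphi)=\mathbb EX_N(\varphi)^2,\qquad m_N(F)=\frac1N\mathbb E\sum_iF(x_i).$$
For every $\xi$ and every bounded continuous $F$, we have $m_N(F)\to\int F\,d\mu_\xi$.

### 6.1. Continuity of the droplet

Add the inequality $\int\zeta_U\,d(\mu_{U'}-\mu_U)\ge0$ to the one obtained by exchanging $U$ and $U'$. This gives
$$\|\nabla g*(\mu_U-\mu_{U'})\|_2^2\le\int(U'-U)\,d(\mu_U-\mu_{U'}).\tag{6.1}$$
The constants $c_\xi=\iint g\,d\mu_\xi d\mu_\xi+\int U_\xi d\mu_\xi$ are bounded, and $U_\xi\le c_\xi$ on $\Sigma_\xi$. So the droplets lie in a fixed ball, and the densities $\rho_\xi$ of $\mu_\xi$ are uniformly bounded.

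By (6.1), $\mu_\xi$ is weakly continuous in $\xi$. Hence $g*\mu_\xi$, $c_\xi$ and $\zeta_\xi-V$ are continuous in $\xi$ in the uniform norm. We use two consequences.

* If $\mathcal N\subset\mathbb R^d$ is open, then $\{\xi:\Sigma_\xi\subset\mathcal N\}$ is open.
* The map $\xi\mapsto\rho_\xi$ is continuous into $L^2$, because $\|\rho_\xi\|_2^2=\int\Delta U_\xi\,d\mu_\xi$ is continuous.

### 6.2. The variance on average

**Lemma 13.** *Let $\varphi,\psi\in\mathcal S$, with $\psi-\varphi$ equal to a constant on an open set $\mathcal N$. Let $\mathcal K$ be a compact set of parameters $\xi$ for which $\Sigma_\xi\subset\mathcal N$. Then*
$$\limsup_N\int_{\mathcal K}\sigma_N(\varphi)\,d\xi\le|\mathcal K|\,\|\nabla\psi\|_2^2 .$$

*Proof.* First let $\varphi=\sum_{j\le J}c_j\chi_j\ne0$. Decompose the cube into segments parallel to the vector $(c_j/a_j)_{j\le J}$. On each segment the potential has the form $U+t\varphi$, and
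$$\sigma_N(\varphi)=-\frac d{dt}m_N(\varphi).\tag{6.2}$$
The monotone functions $m_N(\varphi)$ converge pointwise to $m(t)=\int\varphi\,d\mu_{U+t\varphi}$. So the measures $\sigma_N(\varphi)\,dt$ have mass at most $2\|\varphi\|_\infty$ and converge weakly to $-dm$.

Suppose the droplets at $t$ and $t'$ lie in $\mathcal N$, and let $\tau$ be the difference of the two equilibrium measures. By (6.1),
$$|m(t)-m(t')|^2=\Big|\int\psi\,d\tau\Big|^2\le\|\nabla\psi\|_2^2\,\|\nabla g*\tau\|_2^2\le\|\nabla\psi\|_2^2\,|t-t'|\,|m(t)-m(t')|.$$
The same calculation with $\varphi$ in place of $\psi$ holds for all $t,t'$. Thus $m$ is Lipschitz, and $|m'|\le\|\nabla\psi\|_2^2$ a.e. on the part of the segment in $\mathcal K$. Apply the portmanteau theorem on each segment, and then the reverse Fatou lemma across segments. This proves the claim for finite combinations.

In general, $\varphi=\sum c_j\chi_j$ in $\mathcal S$, with rapidly decreasing coefficients. Let $r_J=\sum_{j>J}c_j\chi_j$. Integrating (6.2) in $\xi_j$ gives $\int\sigma_N(\chi_j)\,d\xi\le\|\chi_j\|_\infty/a_j$. Since $\sigma_N^{1/2}$ is a seminorm,
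$$\sup_N\Big(\int\sigma_N(r_J)\,d\xi\Big)^{1/2}\le\sum_{j>J}|c_j|\big(\|\chi_j\|_\infty/a_j\big)^{1/2}\longrightarrow0 .$$
Apply the first case to $\varphi-r_J$ and $\psi-r_J$, and let $J\to\infty$. ∎

### 6.3. A sum rule

For $v\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, set
$$D_v=\frac1{N\sqrt b}\sum_i\big(b\,v(x_i)\cdot\nabla_iH-\operatorname{div}v(x_i)\big).$$
Integration by parts gives
$$\mathbb E(FD_v)=\frac1{N\sqrt b}\,\mathbb E\sum_iv(x_i)\cdot\nabla_iF,\qquad\text{so}\qquad\mathbb E\big(X_N(\varphi)D_v\big)=m_N(v\cdot\nabla\varphi).\tag{6.3}$$
With $v_i=v(x_i)$, a second integration by parts gives
$$\mathbb ED_v^2=\frac1{N^2}\mathbb E\Big(\sum_{i<j}(v_i-v_j)\cdot\nabla^2g(x_i-x_j)(v_i-v_j)+N\sum_iv_i\cdot\nabla^2U_\xi(x_i)v_i+\frac1b\sum_i\operatorname{tr}\big(\nabla v(x_i)^2\big)\Big).$$
The first sum is singular, but it can be cancelled exactly. Let $J_0=I$. Let $J_\alpha$, $\alpha\neq0$, run over the matrices $E_{pq}-E_{qp}$ with $p<q$, where $E_{pq}$ are the matrix units. Lagrange's identity says
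$$\sum_\alpha(k\cdot J_\alpha y)^2=|k|^2|y|^2,\qquad\text{that is,}\qquad\sum_\alpha J_\alpha y\otimes J_\alpha y=|y|^2I.\tag{6.4}$$
Summing over the fields $J_\alpha v$ therefore replaces each Hessian by its trace. Since $\Delta g=0$ away from the origin, we obtain:

**Lemma 14.** *Uniformly in $\xi$,*
$$\sum_\alpha\mathbb ED_{J_\alpha v}^2=m_N(|v|^2\Delta U_\xi)+O\big(1/(Nb)\big).$$

Let $\mathsf P$ be the orthogonal projection of $L^2(\mathbb R^d;\mathbb R^d)$ onto gradients. In Fourier space, (6.4) gives the matching identity
$$\sum_\alpha\|\mathsf PJ_\alpha w\|_2^2=\|w\|_2^2.\tag{6.5}$$

### 6.4. The linear statistic is close to some $D_v$

Fix $\delta\in(0,1)$ and a parameter $\xi^0$ for which $(U_{\xi^0},\varphi)$ is good. Write $\Sigma,\rho,Q$ for its droplet, its density and $Q_{\xi^0}(\varphi)$. We make three choices.

*(i) A field $v\in C_c^\infty$ such that, for $w=\rho v$, both $\|\mathsf Pw\|_2^2$ and $\langle w,\nabla\varphi\rangle$ differ from $Q$ by less than $\delta$.*

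Let $\mathcal H$ be the orthogonal complement, within the gradients, of those that vanish a.e. on $\Sigma$. Then $Q$ is the squared norm of the projection of $\nabla\varphi$ onto $\mathcal H$. Since $\rho$ is bounded and positive a.e. on $\Sigma$, the fields $\mathsf P(\rho v)$ are dense in $\mathcal H$. Choose $\mathsf Pw$ close to that projection.

*(ii) A function $\psi_0\in\mathcal S$ with $\|\nabla\psi_0\|_2^2<Q+\delta$ and $\psi_0-\varphi$ constant on an open set $\mathcal N\supset\Sigma$.*

In case (a), take $\psi_0=\varphi$. In case (b), the minimizer $\psi$ defining $Q$ equals $\varphi+c$ on $\Sigma$, by connectedness. Let $\theta\in C_c^\infty$ equal $1$ near $\Sigma$. The function $\psi-\varphi-c\theta$ vanishes on the Lipschitz set $\Sigma$, so it is an $\dot H^1$ limit of functions in $C_c^\infty(\mathbb R^d\setminus\Sigma)$. Add such an approximation to $\varphi+c\theta$.

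*(iii) Functions $\psi_\alpha\in C_c^\infty$, $\alpha\ne0$, with $\sum_{\alpha\ne0}\|\nabla\psi_\alpha-\mathsf PJ_\alpha w\|_2^2<\delta$.*

Put $\varphi_0=\varphi$, and $\varphi_\alpha=\psi_\alpha$ for $\alpha\ne0$. Define the continuous functions
$$q(\xi)=\int v\cdot\nabla\varphi\,d\mu_\xi,\qquad \Gamma(\xi)=\sum_\alpha\|\nabla\psi_\alpha\|_2^2+\int|v|^2\Delta U_\xi\,d\mu_\xi-2\sum_\alpha\int J_\alpha v\cdot\nabla\varphi_\alpha\,d\mu_\xi .$$
At $\xi^0$, the middle term of $\Gamma$ is $\|w\|_2^2$. So by (6.5),
$$\Gamma(\xi^0)=\|\nabla\psi_0\|_2^2+\|\mathsf Pw\|_2^2-2\langle w,\nabla\varphi\rangle+\sum_{\alpha\ne0}\|\nabla\psi_\alpha-\mathsf PJ_\alpha w\|_2^2<5\delta .$$
Whenever $\Sigma_\xi\subset\mathcal N$, the definition of $Q_\xi$ gives
$$2q(\xi)-\|\mathsf P(\rho_\xi v)\|_2^2\le Q_\xi(\varphi)\le\|\nabla\psi_0\|_2^2.$$
Since $\delta$ is arbitrary, this shows in particular that $Q_\xi(\varphi)$ is continuous at good parameters. By §6.1, $\xi^0$ has an open neighbourhood $\mathcal O$ on which
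$$\Sigma_\xi\subset\mathcal N,\qquad\Gamma(\xi)<5\delta,\qquad|q(\xi)-Q_\xi(\varphi)|<4\delta.$$

Let $R_N(\xi)=\mathbb E(X_N(\varphi)-D_v)^2$. By (6.3),
$$R_N\le\sum_\alpha\mathbb E\big(X_N(\varphi_\alpha)-D_{J_\alpha v}\big)^2=\sum_\alpha\Big(\sigma_N(\varphi_\alpha)+\mathbb ED^2_{J_\alpha v}-2m_N(J_\alpha v\cdot\nabla\varphi_\alpha)\Big).$$
Lemmas 13 and 14 and dominated convergence give, for every compact $\mathcal K\subset\mathcal O$,
$$\limsup_N\int_{\mathcal K}R_N\,d\xi\le\int_{\mathcal K}\Gamma\,d\xi\le5\delta|\mathcal K|.\tag{6.6}$$

### 6.5. Conclusion

Fix $\xi\in\mathcal O$, and write $X=X_N(\varphi)$ and $q_N=m_N(v\cdot\nabla\varphi)$. Then $q_N\to q(\xi)$. By (6.3),
$$|\sigma_N(\varphi)-q_N|=|\mathbb EX(X-D_v)|\le\sqrt{\sigma_N(\varphi)R_N},$$
and hence
$$|\sigma_N(\varphi)-q_N|\le R_N+\sqrt{|q_N|R_N}.\tag{6.7}$$

Let $\Psi(s)=\mathbb Ee^{isX}$. Applying (6.3) with $F=e^{isX}$ gives
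$$\Big|\Psi'(s)+s\,\mathbb E\Big(e^{isX}\frac1N\sum_i(v\cdot\nabla\varphi)(x_i)\Big)\Big|\le\sqrt{R_N}.$$
By the law of large numbers, $|\Psi'(s)+sQ_\xi(\varphi)\Psi(s)|\le\sqrt{R_N}+|s|(4\delta+o(1))$. Integrating this differential inequality,
$$\big|\Psi(s)-e^{-s^2Q_\xi(\varphi)/2}\big|\le|s|\sqrt{R_N}+s^2(2\delta+o(1)).\tag{6.8}$$

The event in the theorem is covered by countably many neighbourhoods $\mathcal O$. Up to measure $\delta$, it is therefore a finite disjoint union of compact sets, each contained in one such neighbourhood and equipped with its field $v$. By (6.6) and Markov's inequality, $R_N\le\sqrt\delta$ on the event outside a set of measure $\delta+5\sqrt\delta+o(1)$. Since $Q_\xi(\varphi)\le\|\nabla\varphi\|_2^2$ and $\delta$ is arbitrary, (6.7) and (6.8) prove Theorem 3. ∎

**Remark 15 (exceptional potentials exist).** Take $U=|x|^2$, and fix a centred spherical shell inside the droplet. For fixed $N$, as $b\to\infty$ along a subsequence, the Gibbs measure converges to a rotation-invariant law on ground states. For large $N$, every ground state has particles in the open shell. By rotation invariance, the configuration in the shell cannot be deterministic.

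So the smooth functions supported in the closed shell that have zero variance under this law form a proper closed subspace. By Baire's theorem, some $\varphi$ avoids these subspaces for all large $N$. If $b_N$ is chosen large enough, then $\mathbb EX_N(\varphi)^2\to\infty$. Thus Theorem 3 cannot hold for every potential in its full range of temperatures.
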